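# Every non-real number field is the invariant trace field of a hyperbolic 3-manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every non-real number field $k\subset\mathbb C$, together with any division quaternion algebra over it, is realized by a closed hyperbolic 3-manifold. We also prove that the Bloch invariants of these manifolds span $\mathcal B(k)\otimes\mathbb Q$. Both results follow from a construction of closed hyperbolic 3-manifold groups inside cocompact lattices of $\mathrm{PSL}_2(\mathbb C)\times H$.

## 1. Introduction

Bergeron, Falbel and Guilloux [BFG] attach a volume to a 3-dimensional complex decorated by flags. For a closed complex with a unipotent decoration, this volume comes from the Bloch group. Garoufalidis, Thurston and Zickert [GTZ] develop the analogous theory for $\mathrm{SL}_n$. It is natural to ask whether these invariants go beyond those of hyperbolic manifolds. This leads to two problems stated by Neumann [Ne, Conjecture 1 and Question 2.8]; the first goes back to Neumann and Reid.

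1. Is every non-real number field $k\subset\mathbb C$, with every quaternion algebra over it, realized as the invariant trace field and quaternion algebra of a hyperbolic 3-manifold?
2. Do the Bloch invariants of manifolds with invariant trace field in $k$ generate $\mathcal B(k)$, or at least $\mathcal B(k)\otimes\mathbb Q$?

To our knowledge, the best previous results concern special fields. Arithmetic manifolds realize the fields with one complex place and span their rational Bloch groups. Neumann and Reid realized the non-real multiquadratic fields [MR, Theorem 5.6.4], and Meyer, Millichap and Trapp realized a family of CM fields [MMT]. There is extensive computational evidence [NY, GH]. The analogue of the first problem for surfaces, which are not rigid, was solved by Jeon [Je].

**Theorem A.** *Let $k\subset\mathbb C$ be a number field not contained in $\mathbb R$, and let $A$ be a division quaternion algebra over $k$.*

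1. *There is a closed orientable hyperbolic 3-manifold with invariant trace field $k$, invariant quaternion algebra $A$, and integral traces.*
2. *The Bloch invariants of such manifolds span $\mathcal B(k)\otimes\mathbb Q$.*

This settles the trace field conjecture and the rational form of the second problem. We do not treat the split algebra $M_2(k)$, or generation over $\mathbb Z$. Applying the Bloch–Wigner dilogarithm gives the following.

**Corollary B.** *The volume of every element of $\mathcal B(k)$ is a rational linear combination of volumes of closed hyperbolic 3-manifolds with invariant trace field $k$. In particular, this holds for the closed unipotent flag complexes of [BFG] with coordinates in $k$.*

Let $H$ be a connected semisimple Lie group, possibly trivial, with trivial centre and no compact factors. Let $Y$ be its symmetric space. Put $G=\mathrm{PSL}_2(\mathbb C)\times H$ and $X=\mathbb H^3\times Y$.

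**Theorem C.** *Let $\Gamma<G$ be a torsion-free cocompact lattice and let $\eta>0$. Then $H_3(\Gamma;\mathbb R)$ is spanned by the fundamental classes of subgroups $\Pi<\Gamma$ such that:*

- *$\Pi$ projects isomorphically onto a cocompact lattice of $\mathrm{PSL}_2(\mathbb C)$;*
- *some element of $\Pi$ has translation length on $Y$ less than $\eta$ times its translation length on $\mathbb H^3$.*

Section 2 gives a criterion for turning positive weights on tiles into manifolds. Section 3 applies it in dimension two to produce equidistributed, almost flat surfaces in $\Gamma\backslash X$. Sections 4–6 join these surfaces by truncated polyhedra with small dihedral angles and verify the criterion in dimension three. Section 7 completes the proofs.

Neumann [Ne] proposed looking for the manifolds inside $\Gamma\backslash X$. The use of almost flat surfaces is inspired by Kahn and Markovic [KM]. Passing from invariant measures to finite gluings follows Bowen [Bo] and Agol [Ag], and our use of finite covers follows Agol and Wise.

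Chains and homology have real coefficients throughout.

## 2. Assembling tiles

We use the malnormal special quotient theorem [Wi, AGM], together with group-theoretic Dehn filling [Os], in the following form. Let $P$ be hyperbolic and virtually compact special, and let $P_1,\dots,P_r$ be a malnormal family of quasiconvex subgroups. Then there are finite-index subgroups $\dot P_i<P_i$ such that, for all finite-index normal subgroups $N_i\lhd P_i$ contained in $\dot P_i$, the group $P/\langle\!\langle N_1,\dots,N_r\rangle\!\rangle$ is residually finite and each $P_i/N_i$ injects into it.

**Lemma 2.1.** *Let $Q$ be a finite complex, and let $Q_0\subset Q$ be a subcomplex whose components finitely cover components of a complex $W$. Suppose each component of $Q$ has a hyperbolic, virtually compact special fundamental group, in which the components of $Q_0$ inject as a malnormal quasiconvex family. Then $Q$ has a finite cover of constant degree in which all components of the preimage of $Q_0$ over any one component of $W$ are isomorphic covers of it.*

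*Proof.* For each component of $W$, choose a finite-index normal subgroup of its fundamental group contained in all the relevant $\dot P_i$. Use these as the $N_i$. Each $P$ has a finite quotient whose kernel meets $P_i$ exactly in $N_i$. Take the corresponding covers, and equalize their degrees by taking copies. ∎

We also use an elementary fact: a nonnegative solution of a finite homogeneous linear system with integer coefficients is a positive combination of nonnegative integer solutions.

### The criterion

Let $d\in\{2,3\}$. A *tile system* consists of sets of tiles, faces and ridges, on each of which $\Gamma$ acts freely with finitely many orbits, with the following invariant data.

- Each tile is an oriented simplicial $d$-polytope with at most 14 faces. Its cells of codimension one and two are identified with faces and ridges, injectively and compatibly with incidence. The tiles containing a face fall on its two *sides*, according to the orientation they induce. If $d=3$, we truncate all vertices.
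- The faces containing a ridge $e$ have positions on a circle of length $2\pi$. Each tile at $e$ spans an arc of length in $(0,\pi)$ between its two faces at $e$. Tiles on opposite sides of a face span arcs on opposite sides of its position.

A *star* at $e$ is a cyclic sequence of tiles, consecutive ones sharing a face at $e$, whose arcs go once around the circle. An *assembly* is a compact oriented manifold made from finitely many copies of tiles by pairing all faces through elements of $\Gamma$, so that the tiles around every ridge form a star. An assembly has holonomy in $\Gamma$. Its *count vector* records the number of copies of each orbit of tiles.

A *door* is a face together with one tile on each side. A *marked star* is a star with two chosen doors, whose faces are separated by at least three tiles in each direction. The pair of doors is its *passage*.

Suppose we have invariant weights $m(\tau)>0$ on tiles and invariant nonnegative weights on marked stars. Consider three conditions.

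**(A1)** For each ridge $e$ of $\tau$, the marked stars at $e$ containing $\tau$ have total weight $m(\tau)$.

**(A2)** For each door $B$, the stars at $e$ marked at $B$ have the same total weight for all ridges $e$ of the face of $B$.

Let $\pi_{\tau,e}$ be the probability law of the passage of a marked star at $e$, conditioned to contain $\tau$. Obtain $\pi'_{\tau,e}$ from it by deleting the passages that have a door at a face of $\tau$. Let $N_j(\tau,e)$ be the set of tiles within $j$ steps of $\tau$, where a step passes to any tile sharing a face at $e$.

**(A3)** For all $\tau$ and $e$,
$$\sum_a\ \min_{\tau'\in N_2(\tau,e)}\pi'_{\tau',e}(a)\ \ge\ 1-\delta .$$

**Theorem 2.2.** *There is an absolute constant $\delta>0$ such that (A1)–(A3) imply that $m$ is a positive combination of count vectors of assemblies.*

*Proof.* We first build walls out of doors. We then glue tiles into a manifold whose unpaired faces cover the walls, and close it up in a finite cover. In this proof $C$ denotes absolute constants.

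**Step 1: walls.** Take copies of doors, each regarded as a copy of its face, and glue them in pairs along ridges according to passages. By (A2), the weights of doors and passages solve the linear equations for such a gluing. They are therefore realized by a finite complex $W$ whose components carry positive weights.

A passage matches the sides of its two doors that face the same arc. After taking a double cover and halving the weights, we may assume that $W$ is two-sided.

A *label* at $e$ is a ridge of $W$ of type $\Gamma e$. It determines a passage at $e$. Regard $\pi_{\tau,e}$ and $\pi'_{\tau,e}$ as measures on labels, dividing the mass of each passage in proportion to the weights. Condition (A3) persists. A star through a face $f$ has one tile on each side of it, so for $e\subset f$,
$$\sum_\tau m(\tau)\pi_{\tau,e}\quad\text{is the same on the two sides of }f.\tag{2.1}$$

Call a label *black at $f$* if its passage has a door at $f$. A cell $w$ of $W$ with door $(\tau,f,\tau')$ puts such a label on each ridge of $f$. Each of these labels has $\pi_{\tau,e}$-mass $\operatorname{wt}(w)/m(\tau)$. All labels black at $f$ with positive mass at $\tau$ arise in this way.

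**Step 2: coupling the labels.** We construct a probability measure $P_\tau$ on labellings of all the ridges of $\tau$, with three properties.

1. In each labelling of positive mass, at most one face, called *black*, is labelled by a cell of $W$. No other label is black at a face of $\tau$. A cell $w$ whose door contains $\tau$ has mass $\operatorname{wt}(w)/m(\tau)$.
2. Let $J_{\tau,f}$ be the marginal on $f$ of the part of $P_\tau$ where $f$ is not black. Then $\sum m(\tau)J_{\tau,f}$ is the same on the two sides of $f$.
3. If a labelled tile has a black face and matches a second labelled tile across an adjacent face, then the second tile has no black face.

Take the minimum of $\pi'_{\tau',e}$ as $\tau'$ ranges over the tiles containing $f$, over $N_1(\tau,e)$, and over $N_2(\tau,e)$. Normalize these three minima to probability measures $\rho_{f,e}$, $\alpha_{\tau,e}$ and $\sigma_{\tau,e}$. For tiles $\tau,\tau'$ containing $f$, condition (A3) gives
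$$\pi_{\tau,e}\ge(1-\delta)\rho_{f,e},\qquad \rho_{f,e}\ge(1-\delta)\alpha_{\tau',e},\qquad \min(\rho_{f,e},\alpha_{\tau',e})\ge(1-\delta)\sigma_{\tau,e}.\tag{2.2}$$
A superscript denotes a product measure over the indicated ridges, and brackets denote a point mass. We omit subscripts when they are clear.

The part of $P_\tau$ with a black face is
$$K_\tau=\sum_{f\subset\tau}\sum_w\frac{\operatorname{wt}(w)}{m(\tau)}\,[w]\otimes\alpha_\tau^{\tau\setminus f},$$
where $w$ runs over the cells whose door is at $f$ and contains $\tau$. Its mass is at most $C\delta$.

Call a label $l$ at $e\subset f$ *special for $f$* if one of its doors contains a tile $\tau(l)$ whose other face at $e$ is $f$. This tile is unique. Put
$$S_{\tau,f}=\sum_{e\subset f}\ \sum_{l\text{ special}}\pi_{\tau,e}(l)\,[l]\otimes\alpha_{\tau(l)}^{f\setminus e}.$$
Obtain $r_e$ from $\pi_{\tau,e}$ by subtracting the part black at $f$ and the $e$-marginal of $S_{\tau,f}$. The measures $r_e$, for $e\subset f$, have a common mass $M$. Since $\rho_{f,e}$ vanishes on labels black or special for $f$, (2.2) gives $r_e\ge(1-C\delta)\rho_{f,e}$. Define
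$$J_{\tau,f}=S_{\tau,f}+\sum_{e\subset f}r_e\otimes\rho^{f\setminus e}-(d-1)M\rho^f.$$
This is linear in the $\pi_{\tau,e}$, with coefficients depending only on $f$. So (2.1) gives the balance required in property 2. It remains to realize these prescribed marginals.

Subtract from $J_{\tau,f}$ the contributions of $K_\tau$ in which another face is black, and call the result $J'_f$. The contributions of adjacent black faces are summands of $S_{\tau,f}$. The others are at most $C\delta\rho^f$. The marginals of $J'_f$ are $p_e=\pi_{\tau,e}-(K_\tau)_e$. They do not depend on $f$, and they have mass $M'=1-|K_\tau|$.

Write $r_e$ as $(1-C\delta)\rho_{f,e}$ plus a nonnegative remainder. Let $u_e$ be this remainder plus the mass on the special labels that are left. Then $u_e$ has mass at most $C\delta$, and (2.2) gives
$$J'_f\ge\tfrac34\sum_e u_e\otimes\sigma^{f\setminus e}+(1-C\delta)\rho^f,\qquad p_e\le u_e+(1+C\delta)\rho_{f,e}.$$
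Now write $\rho_{f,e}=(1-\delta)\sigma_{\tau,e}+\rho'_e$ with $\rho'_e\ge0$. Expanding the product,
$$(1-C\delta)\rho^f\ge(1-C'\delta)\sigma^f+\tfrac34\sum_e\rho'_e\otimes\sigma^{f\setminus e}.$$
Together these inequalities yield
$$D_f:=J'_f-\tfrac12\sum_e p_e\otimes\sigma^{f\setminus e}+\left(\tfrac d2-1\right)M'\sigma^f\ \ge\ -C\delta\,\sigma^f.$$
Hence, for small $\delta$, the measure
$$P'_\tau=M'\sigma^\tau+\sum_{f\subset\tau}D_f\otimes\sigma^{\tau\setminus f}$$
is nonnegative.

The signed measure $D_f$ has mass zero and $e$-marginal $\frac12(p_e-M'\sigma_{\tau,e})$. Every ridge of $\tau$ lies in two faces, and two faces share at most one ridge. It follows that the $f$-marginal of $P'_\tau$ is exactly $J'_f$.

Set $P_\tau=K_\tau+P'_\tau$. Property 2 now holds. Property 1 holds because $p_e$ vanishes on labels black at a face of $\tau$. For property 3, consider the label on the ridge common to the black face and the matching face. It has $\alpha$-mass zero in the second tile. It is also not black there, because its doors are at least three tiles apart. So it does not occur in the measure $K$ of the second tile.

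**Step 3: gluing.** The weights $m(\tau)P_\tau$ solve a finite integer linear system: each labelled non-black face, and each cell of $W$, receives equal weight from its two sides. It suffices to turn each nonnegative integer solution, supported on the same labelled tiles, into an assembly with proportional count vector.

Pair the non-black faces arbitrarily, respecting labels and sides. Follow the tiles around a ridge with label $l$. Each lies in a star with the passage of $l$. The sequence therefore cannot jump over either door of $l$, and it stops at a black face on reaching one. So it sweeps exactly one of the two arcs between the doors.

We obtain a manifold $Q$ homotopy equivalent to its dual graph. Its black faces form a cover $Q_0$ of $W$, with equal degrees over the two sides of each component.

Let $T$ be the universal cover of a component of the dual graph. A lifted component of $Q_0$ determines a subtree of $T$, consisting of the tiles around its ridges. Indeed, this graph branches only at tiles on its own black faces, and it maps locally injectively to $T$. In particular, $Q_0$ is $\pi_1$-injective.

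Consider a path common to the subtrees of two distinct lifted components. At an interior vertex of the path, the tile must have a black face belonging to one of them. Otherwise both components would contain the unique ridge shared by the two faces that the path crosses there. By property 3, the path cannot have two consecutive interior vertices. So it has length at most two.

Thus the components of $Q_0$ give malnormal families of finitely generated subgroups of free groups. Apply Lemma 2.1, and glue the lifted components over opposite sides of $W$ in pairs. At each ridge two complementary arcs are joined, so the result is an assembly. ∎

## 3. Almost flat surfaces

A *flat* is a pair consisting of a cooriented plane in $\mathbb H^3$ and a point of $Y$. Let $V$ be the space of flats, with its $G$-invariant measure $dv$. Fix the standard map $\iota:\mathbb H^2\to\mathbb H^3\times\{y_0\}$.

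Let $\mathcal T$ be the tiling of $\mathbb H^2$ by equilateral triangles with valence $6n$, where $n$ is a large absolute constant. Gluing two of these triangles gives a torus with one cone point of order $n$. Let $\Delta<\mathrm{PSL}_2(\mathbb R)$ be its orbifold group.

A *surface family* is a finite list, with repetitions allowed, of closed surfaces $S_j=\Lambda_j\backslash\mathbb H^2$ with $\Lambda_j<\Delta$, homomorphisms $\phi_j:\Lambda_j\to\Gamma$, and smooth $\phi_j$-equivariant maps $F_j:\mathbb H^2\to X$. A *sheet* consists of an index $j$, a coset $\gamma\phi_j(\Lambda_j)$, and a coorientation. We picture it as one side of $\gamma F_j(\mathbb H^2)$.

**Proposition 3.1.** *There is a sequence of surface families with the following properties.*

*(a) For fixed $r$ and $R$, on each ball of radius $R$ a $G$-translate of $F_j$ is $o(1)$-close to $\iota$ in $C^r$, uniformly in $j$ and the ball.*

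*(b) There are numbers $\mu>0$ such that $\mu\sum_v[v^o]\to dv$ on compactly supported continuous functions, uniformly for $o$ in compact subsets of $X$.*

In (b), the sum runs over sheets, and $v^o$ is defined as follows. By (a), the projection of $v$ to $\mathbb H^3$ has principal curvatures $o(1)$. It is therefore a properly embedded plane, with a unique point nearest to the projection of $o$. The *flattening* $v^o\in V$ consists of the tangent plane and the $Y$-coordinate at that point.

*Proof.* **Random bending.** Triangulate $\mathbb R^2/\mathbb Z^2$ with edges $(1,0),(1,1),(0,1)$, and take the simple closed curve $3x+7y\in\frac12+\mathbb Z$. Its geodesic representative on $\Delta\backslash\mathbb H^2$ is simple and crosses the triangles in the same pattern. Its lifts are disjoint lines $L\subset\mathbb H^2$.

Let $T_L\cong\mathbb C^\times$ be the subgroup of $\mathrm{PSL}_2(\mathbb C)$ fixing both endpoints of $L$. Choose independent random elements $z_L\in T_L\times H$, uniform in small symmetric open neighbourhoods of the identity, with the neighbourhoods chosen $\Delta$-equivariantly.

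Assign elements $g_p\in G$ to the vertices $p$ of $\mathcal T$ as follows. One of them is distributed by Haar measure, and crossing $L$ multiplies on the right by $z_L^{\pm1}$, according to direction. The resulting measure does not depend on the initial vertex. It is invariant under left multiplication and under $(p,g)\mapsto(\lambda p,g\lambda^{-1})$ for $\lambda\in\Delta$.

The edges at $p$ fall into blocks of three, crossed by 3, 10 and 7 lines. Since the star of $p$ is convex, different blocks meet different lines. Within a block, the elements $g_p^{-1}g_{p'}$ at the three neighbours $p'$ are
$$w_1,\qquad w_1w_2w_3,\qquad w_1w_2,$$
where the $w_i$ are independent products of three or four of the $z_L^{\pm1}$.

For three distinct lines, the product map $T_{L_1}\times T_{L_2}\times T_{L_3}\to\mathrm{PSL}_2(\mathbb C)$ is generically a submersion. This is because the complex distance from $L_1$ to $zL_3$ is nonconstant for $z\in T_{L_2}$. So the blocks are independent and have lower semicontinuous densities on $G^3$.

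**Rounding.** Choose a torsion-free finite-index subgroup $\Delta_0<\Delta$ for which $\Delta_0\backslash\mathcal T$ is simplicial. Round each $g_p$ to a fine $\Gamma$-invariant net with finitely many orbits, equivariantly under $\Gamma$ and $\Delta_0$.

A tile is a triangle of $\mathcal T$ with its three rounded values, modulo $\Delta_0$. Its weight is the measure of the event that these values occur, and we discard tiles of weight zero. Faces and ridges come from edges and vertices in the same way. Angles are those of $\mathcal T$. Weight the rounded stars by their measure, and mark a uniformly random pair of opposite edges. Then (A1) and (A2) hold.

To check (A3), fix a tile $\tau$ at $p$. With probability $1-O(1/n)$, both marked edges are more than ten edges from $\tau$. In that case the six outer vertices of the doors lie in blocks disjoint from those of all tiles in $N_2(\tau,p)$. Conditioning on any such tile therefore affects the doors only through the position of $g_p$ within its rounding cell.

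The joint density of the six relative values dominates a continuous compactly supported function of integral arbitrarily close to one. If the net is fine enough, all translates of this density by elements of one rounding cell have a common minorant of mass at least $1-\delta/2$. This proves (A3) for fixed large $n$.

**The surfaces.** Theorem 2.2 gives closed surfaces covering $\Delta_0\backslash\mathbb H^2$. Take integer multiplicities for which their total count vector is nearly proportional to $m$. On the universal cover of each surface we have rounded values satisfying $\hat g_{\lambda p}=\phi(\lambda)\hat g_p\lambda^{-1}$.

Define $F(x)$ as the barycentre of the points $\hat g_p\iota(x)$, weighted by a fixed smooth $\Delta$-invariant partition of unity with compact supports. Let the bending, the mesh of the net and the error in the multiplicities tend to zero. Then (a) holds.

On each triangle of a fundamental domain for $\Delta_0$, the distribution of $\Gamma\hat g_p$ tends to Haar measure on $\Gamma\backslash G$. So the pointed tangent flats of the sheets, weighted by area, equidistribute. The invariant measure on pointed flats is $dv$ times area. Integrating out the area against a bump function, and using (a), gives (b). ∎

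## 4. Tiles made from flats

Fix a small $\varepsilon>0$. The coorientation of a flat selects a half-space of $\mathbb H^3$. Two flats are *joined* if their half-spaces are disjoint, at distance $\ell\in(\varepsilon,2\varepsilon)$, and their $Y$-coordinates are at distance less than 1. Write $\ell=\varepsilon s$.

A *simplex* is a set of pairwise joined flats. A *weak simplex* is defined in the same way with non-strict inequalities.

### Shapes and angles

Represent half-spaces by unit vectors in $\mathbb R^{3,1}$. Suppose $-\langle v_0,v_1\rangle=c=\cosh\ell$. Let $u,u'$ have inner products $-(a,b)$ and $-(a',b')$ with $(v_0,v_1)$. Put $D=-\langle u,u'\rangle$ and $R(u,u')=aa'+bb'+c(ab'+a'b)$.

Projecting to $\{v_0,v_1\}^\perp$ shows that the angle $\theta$ between the faces $v_0v_1u$ and $v_0v_1u'$ satisfies
$$\cos\theta=\frac{R(u,u')-D(c^2-1)}{\sqrt{(R(u,u)+c^2-1)(R(u',u')+c^2-1)}}.$$
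When $a=b=a'=b'=1$, this becomes
$$\sin^2(\theta/2)=\tfrac{1+D}2\tanh^2(\ell/2).\tag{4.1}$$
The expression for $\cos\theta$ equals 1 whenever $c=1$. So $\theta/\ell$ is analytic in the Gram entries near $a=b=a'=b'=c=1$, where its value is $\sqrt{(1+D)/2}$.

We use two kinds of *flat tile*.

**Tetrahedra.** These are the simplices with four vertices. Their Gram matrices are close to the nondegenerate Gram matrix of four mutually tangent circles. Hence the six lengths are free parameters, and they determine the configuration in $\mathbb H^3$ up to isometry. At each edge,
$$\theta=\ell+O(\varepsilon^3),\qquad \partial\theta/\partial s'\asymp\varepsilon^3,\tag{4.2}$$
where $\varepsilon s'$ is the length of the opposite edge.

**Heptagonal bipyramids.** Start with a ring of seven tangent circles between two concentric circles. By (4.1), the distance $L$ between the two polar planes satisfies $\tanh(L/2)=\sin(\pi/7)$. Replace the 21 tangencies by arbitrary small lengths. The sum of the seven angles about the polar axis has nonzero derivative in $L$. So the requirement that this sum equal $2\pi$ determines $L$ analytically in the other Gram entries.

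We use these configurations, requiring the ends of each of the 21 edges to be joined. By (4.1), the angles at polar and equatorial edges are $t_2\ell+O(\varepsilon^3)$ and $t_3\ell+O(\varepsilon^3)$, where we set
$$t_1=1,\qquad t_2=2\cos(\pi/7),\qquad t_3=2/t_2.\tag{4.3}$$
These three numbers form a basis of a real cubic field.

Both kinds of tile are convex polyhedra with hyperideal vertices. Truncating along the vertex planes gives compact simple polyhedra. Their edges of length $\ell$ are the common perpendiculars of those planes.

### The invariant cycle

On each space of flat tiles, take the product of Haar measure on $\mathrm{Isom}(\mathbb H^3)$, Lebesgue measure in the variables $s$, and volume in the $Y$-coordinates. Multiply the measure on bipyramids by a small constant $\omega>0$, independent of $\varepsilon$, to be chosen in Section 6.

Call the result $\mathfrak m$. Its density $w$ with respect to $\prod dv$ is a positive continuous function of the edge lengths.

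The three planes of a triangle have a common orthogonal plane. Reflection in that plane, acting trivially on $Y$, fixes the three flats and preserves $\mathfrak m$. Therefore **the tiles on the two sides of each triangle have equal measure**.

Three points of $Y$ at pairwise distance at most 1 lie in a ball of radius less than 1. By compactness, the volume of the $Y$-coordinates completing a weak triangle to either kind of tile is bounded above and below, independently of $\varepsilon$.

### Acyclicity

For a weak simplex $\sigma$, let $N(\sigma)\subset V$ be the open set of flats joined to all its vertices. Let $\operatorname{Lk}(\sigma)$ be the abstract simplicial complex of simplices in $N(\sigma)$. We allow $\sigma=\emptyset$.

**Lemma 4.1.** *If $\sigma$ has $j\le3$ vertices, then $\widetilde H_i(\operatorname{Lk}\sigma)=0$ for $i\le2-j$.*

*Proof.* For $j=3$ this says that $N(\sigma)$ is nonempty, which we have seen.

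For $j=2$, the space $N(\sigma)$ is the product of a circle, two intervals and a convex set. For $j=1$, it is the product of $\mathbb H^2$, an interval and a ball. For $j=0$, it is $V\simeq S^2$. These spaces are connected, and nearby vertices have a common neighbour. So the links are connected.

Let $\mathcal A$ be the sheaf of all real-valued functions, and let $\mathcal E=\mathcal A/\mathbb R$ be its quotient by the locally constant functions. Since $\mathcal A$ is flabby, $H^1(U,\mathcal E)=H^2(U;\mathbb R)$ for open sets $U$. Sections of $\mathcal E$ over $U$ lift to functions when $H^1(U;\mathbb R)=0$.

*Degree one.* Let $j\le1$, and let $f$ be an alternating 1-cocycle on $\operatorname{Lk}\sigma$. If $u,u'$ are neighbours of $v$ in this complex, connect them by a path in $\operatorname{Lk}(\sigma\cup v)$. The path persists near $v$, so $f(\cdot,u)-f(\cdot,u')$ is constant near $v$.

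The functions $f(\cdot,u)$ therefore define a section of $\mathcal E$ on $N(\sigma)$. Lift it to a function $\psi$. Then $f(v,u)-\psi(v)+\psi(u)$ is locally constant in $v$, and by antisymmetry also in $u$. The space of ordered edges of $\operatorname{Lk}\sigma$ is connected. So this function is constant, and being antisymmetric it is zero.

*Degree two.* Let $j=0$, and let $f$ be a 2-cocycle. For each $v$, the germs at $v$ of the functions $f(\cdot,u,u')$ form a 1-cocycle on $\operatorname{Lk}(v)$ with values in the stalk $\mathcal E_v$. By the previous case, their sums along paths depend only on the endpoints. These sums define sections $g_{uu'}$ of $\mathcal E$ on $N(u)\cap N(u')$ for all $u,u'$. They form a Čech cocycle, with a class in $H^2(V;\mathbb R)$.

Take joined flats $u_0,u_1$ and put $U=N(u_0)\cup N(u_1)$. The class vanishes on $U$, since $g_{u_0u_1}$ lifts to the function $f(\cdot,u_0,u_1)$. The connected set $U$ contains $u_0$ and $u_1$, and it is invariant under rotation about their common perpendicular. Rotating a path in $U$ from $u_0$ to $u_1$ sweeps out a sphere of degree $\pm1$ in $V\simeq S^2$. So the class vanishes on $V$.

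Each $N(u)$ is contractible, so there are functions $a_u$ on $N(u)$ with $g_{uu'}=a_{u'}-a_u$ in $\mathcal E$. For joined $u,u'$ the set $N(u)\cap N(u')$ is connected. Hence
$$f(v,u,u')=a_{u'}(v)-a_u(v)+b(u,u')$$
for some function $b$. Antisymmetrizing shows that $f$ is a coboundary. ∎

## 5. An exact positive cycle of sheets

In this section $\varepsilon$ and $\omega$ are fixed, and constants may depend on them. Limits are taken along the sequence of Proposition 3.1.

### Tiles made from sheets

Two sheets are *joined* if their projections to $\mathbb H^3$ have a common perpendicular that leaves each against its coorientation, has length in $(\varepsilon,2\varepsilon)$, and has endpoints whose $Y$-coordinates are at distance less than 1.

An intrinsic geodesic ray in a projected sheet stays within $o(1)$ of a hyperbolic ray with the same origin and nearly the same initial direction. So two joined sheets diverge uniformly away from their perpendicular, as ultraparallel planes do. Together with Proposition 3.1(a), this shows that the perpendicular is unique.

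For three pairwise joined sheets, connect the feet of the perpendiculars by geodesics in the sheets. Up to bounded error this gives a quasigeodesic triangle. It is thin, and its sides diverge uniformly, so it has bounded size.

Flattening a triangle of sheets at a nearby point therefore gives a configuration within $o(1)$ of a weak triangle. A *tile* is now either four pairwise joined sheets, or nine sheets joined as a bipyramid whose flattening is close to a flat bipyramid. Faces are triangles and ridges are edges. The group $\Gamma$ acts on these with finitely many orbits. It acts freely, since a stabilizer preserves a finite subset of $X$.

For each face, choose equivariantly a hexagon in $\mathbb H^3$ bounded by its three perpendiculars and three arcs in the projected sheets, $o(1)$-close in $C^1$ to the flat hexagon. The hexagons and sheets of a tile then bound a cell close to the truncated flat polyhedron. Measure angles at the midpoints of the perpendiculars. This defines a tile system.

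Give a tile with $j$ vertices the weight $m_0(\tau)=\mu^jw(\tau)$, and orient it by $\mathbb H^3$. Proposition 3.1(b) gives the following.

**Counting principle.** Extend a given bounded configuration of faces by a fixed finite pattern of tiles, weighting each new sheet by $\mu$. Then sums of continuous weights over the extensions converge to the corresponding integrals over flats.

The convergence is uniform, because the flattened configurations range over a compact set modulo $\Gamma$ and the joining conditions have null boundary. In particular, every coefficient of $\partial m_0$ is $o(\mu^3)$.

### Degrees and homology classes

Let $z$ be a $\Gamma$-invariant cycle of tiles. Its link at a sheet $v$ is a 2-cycle invariant under the stabilizer $\Gamma_v$, which acts freely on the vertices of the link. So the link has a *degree* $\deg_vz\in H_2(\Gamma_v)=\mathbb R$. We orient $v$ as the boundary of the tiles.

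Let $\widehat X$ be obtained from $X$ by attaching a cone along each sheet, using one cone for its two coorientations. This space is contractible. Send sheets to their cone points, and extend equivariantly over the higher cells. There is an exact sequence
$$0\to H_3(\Gamma)\to H_3(\Gamma\backslash\widehat X)\to\bigoplus_jH_2(S_j)\to H_2(\Gamma).\tag{5.1}$$
The image of $z$ in $H_2(S_j)$ is the difference of its degrees on the two sides. If these differences all vanish, $z$ has a well-defined class $[z]\in H_3(\Gamma)$.

**Proposition 5.1.** *There are invariant weights $m=(1+o(1))m_0$, uniformly over tiles, such that $\partial m=0$ and $\deg_vm$ is independent of $v$. Moreover, far enough along the sequence, every class in $H_3(\Gamma)$ is represented by a signed cycle of tetrahedra with all degrees zero.*

*Proof.* We move the error $\partial m_0$ onto a fixed finite complex of auxiliary vertices, where linear algebra removes it.

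**Probes.** A *probe* is a flat with trivial stabilizer in $\Gamma$. Probes are dense in $V$, by Baire's theorem. Assign equivariantly a point $o(q)\in X$ to each probe $q$.

We use invariant chains whose vertices are sheets and probes. Call a sequence of such chains *controlled* if its probes lie in a fixed finite set of orbits, and the simplices containing a probe $q$ satisfy two conditions:

- their sheets, the perpendiculars between those sheets, and the points assigned to their probes come within a bounded distance of $o(q)$;
- after flattening at $o(q)$ they lie, modulo $\Gamma$, within $o(1)$ of a fixed compact set of weak simplices in which every edge at a probe satisfies the strict inequalities.

Call the sequence *small* if, in addition, the coefficients of simplices with $j$ sheets are uniformly $o(\mu^j)$.

Let $c$ be a fixed finite reduced cycle of probes, of degree at most $2-j$. Suppose it lies in $\operatorname{Lk}\sigma$ for every $\sigma$ in a compact set of weak simplices with $j$ vertices. By Lemma 4.1, it bounds in each of these links. A filling can be perturbed to consist of probes, and it remains valid for nearby $\sigma$. So finitely many fillings serve the whole compact set.

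Consequently, all the local fillings below can be taken from finite lists modulo $\Gamma$, independent of the term of the sequence. This preserves control. We make all choices on orbit representatives, and write $*$ for the join.

**Removing triangles and edges of sheets.** Start with $z=m_0$. For each triangle $f$, choose a probe $q_f$ joined to it, and subtract $(\partial m_0)(f)\,q_f*f$ from $z$. This is a small change. The new boundary has the form $\sum_e e*c_e$, where $e$ runs over edges of sheets and $c_e$ is a 0-chain of probes of norm $o(\mu^2)$.

Since $\partial^2z=0$, the coefficients of $c_e$ sum to zero. Fill $c_e$ by a 1-chain $y_e$ of probes in the link, of norm $o(\mu^2)$, and subtract $e*y_e$.

A sheet has $O(1/\mu)$ edges near any given point. So the boundary is now $\sum_v v*c_v$, where $c_v$ is a locally finite, $\Gamma_v$-invariant 1-cycle of probes with coefficients $o(\mu)$. If $z_v$ denotes the link of $v$ in the current chain, then $c_v=-\partial z_v$.

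**Removing single sheets.** Each sheet $v$ carries the tiling $\mathcal T$. Send a neighbouring sheet to the foot of its perpendicular, and a neighbouring probe $q$ to the point of $v$ nearest $o(q)$ in projection. Then move to the nearest vertex of $\mathcal T$. Extend this to an equivariant chain map $p$, sending edges to averages of shortest edge paths and 2-cells to their unique finite fillings.

In the flat limit, the link of a vertex is a measure cycle, by Section 4. Its image under $p$ is therefore $c_0[\mathcal T]$, where $c_0$ is the same for all sheets. The counting principle, and the smallness of the changes made so far, give
$$p z_v=c_0\mu[\mathcal T]+o(\mu)\tag{5.2}$$
coefficientwise and uniformly.

By local filling over vertices, edges and triangles, construct an augmentation-preserving chain map $i$ from $\mathcal T$ to chains of probes in the link of $v$. In the same way, construct a homotopy $h$ with $\mathrm{id}-ip=\partial h+h\partial$ on the vertices and edges occurring in $c_v$. Both maps are $\Gamma_v$-equivariant, have bounded norm on each cell, and move supports a bounded distance. Put
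$$y_v=i\big(c_0\mu[\mathcal T]-pz_v\big)+hc_v.$$
Then $\partial y_v=c_v$, and the coefficients of $y_v$ are $o(\mu)$ by (5.2).

The cycle $z_v+y_v$ has degree $c_0\mu+o(\mu)$, while $i[\mathcal T]$ has degree one. Add an $o(\mu)$ multiple of $i[\mathcal T]$ to $y_v$ to make that degree exactly $c_0\mu$. Then add the small chain $\sum_v v*y_v$ to $z$.

**Removing the remaining boundary.** Now $\partial z$ consists of triangles of probes, in a fixed finite set of orbits, with coefficients $o(1)$. The degrees on opposite sides of each surface agree. So the relative class of $z$ in $H_3(\Gamma\backslash\widehat X,\Gamma\backslash X)=\bigoplus H_2(S_j)$ vanishes, and $\partial z$ is zero in $H_2(\Gamma)$.

Let $\mathcal P$ be the complex of all simplices of probes. It is a free $\Gamma$-complex, and it is acyclic through degree two by Lemma 4.1 and perturbation. Hence $H_2(\Gamma\backslash\mathcal P)=H_2(\Gamma)$, and $H_3(\Gamma\backslash\mathcal P)\to H_3(\Gamma)$ is onto.

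Thus $\partial z$ lies in a fixed finite-dimensional space of boundaries in $\Gamma\backslash\mathcal P$. A fixed linear right inverse of $\partial$ on that space gives a small filling. Subtracting it makes $z$ a cycle.

**Replacing probes by sheets.** Choose equivariant neighbourhoods of the probes used, small enough that all the joins used persist. Replace each probe $q$ by the average of the $\asymp1/\mu$ sheets whose flattenings at $o(q)$ lie in its neighbourhood, and extend multilinearly. This is a chain map.

Each tetrahedron of sheets arises from boundedly many controlled simplices. So a small 3-chain becomes a chain with coefficients $o(\mu^4)$. Since every tetrahedron has $m_0\asymp\mu^4$, the resulting cycle is $m=(1+o(1))m_0$.

The degrees are unchanged. Replacing neighbours of $v$ preserves the class of its link, and replacing a probe by $v$ adds only translates of finite cycles to that link.

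Finally, apply the same replacement to fixed cycles in $\Gamma\backslash\mathcal P$ representing a basis of $H_3(\Gamma)$. The results have degree zero at every sheet. Their classes are unchanged, because equivariant augmentation-preserving chain maps from $\mathcal P$ to the contractible space $\widehat X$ are equivariantly homotopic. ∎

## 6. Decomposing the cycle into stars

**Proposition 6.1.** *Choose $\omega$ sufficiently small, and then $\varepsilon$ sufficiently small. Far enough along the sequence, any invariant cycle $m=(1+o(1))m_0$ admits weights on marked stars satisfying (A1)–(A3).*

*Proof.* Here constants are independent of $\varepsilon$. From Step 2 on they may depend on $\omega$. All assertions about sheets hold far enough along the sequence, for fixed $\varepsilon$.

Let $m(f)$ be the weight on either side of a face $f$, and put $m(e)=\sum_{\tau\supset e}m(\tau)$. Regard the tiles at $e$ as directed arcs between faces. Then $m$ is a circulation. The weight crossing a generic angular position is the constant *flux*
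$$\Phi_e=\frac1{2\pi}\sum_{\tau\supset e}m(\tau)\theta_{\tau,e}\asymp\varepsilon\,m(e).$$

**Step 1: weights for the doors.** We construct invariant face weights $\nu$ with
$$\nu(f)\asymp\varepsilon\,m(f),\qquad \sum_{f\supset e}\nu(f)=2\Phi_e.\tag{6.1}$$

First work with flats. We seek $\nu$ as $\varepsilon\chi(f)$ times the face marginal of the tetrahedron measure. By (4.2) and (4.3), the required equation has the form
$$\mathbb E(\chi\mid e)=s_e/\pi+O(\omega+\varepsilon^2).$$
The right side is a given continuous invariant function, and the expectation uses the tetrahedron measure. The positive function $\chi_0=4s_1s_2s_3/(9\pi)$ produces the main term.

On continuous $G$-invariant functions of weak edges, define $Tx(e)=\mathbb E(x(e')+x(e'')\mid e)$, where $e',e''$ are the other edges of the face. In the coordinates $s$ and $Y$, this operator is independent of $\varepsilon$. Its kernels vary continuously in $L^1$, so it is compact.

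If $(1+T)x=0$, then $\mathbb E(x(e)+x(e')+x(e''))^2=0$, so the sum vanishes on every weak triangle. Taking equal lengths, and $Y$-coordinates first $(y,y,y)$ and then $(y,y,y')$, gives $x=0$. Thus $1+T$ is invertible. Adding a term $\sum_{e\subset f}x(e)=O(\omega+\varepsilon^2)$ to $\chi_0$ now gives a positive solution. This fixes $\omega$.

Evaluate this solution on sheets. By the counting principle, the equation in (6.1) holds with error $o(\mu^2)$.

To remove the error, consider unoriented flat edges modulo the relations $[e]+[e']+[e'']=0$ for triangles. For a tetrahedron $vuv_1v_2$, these relations give
$$2[vu]=[v_1v_2]-[vv_1]-[vv_2].$$
So $[vu]$ is locally constant in $u$, and likewise in $v$. It is therefore constant, and hence zero. A weak edge lies in a weak triangle whose other two edges are strict. So every weak edge is a finite linear combination of unoriented triangle boundaries, with all other edges strict.

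As in Section 5, take these combinations from a finite list using probes. Multiply them by the errors, and replace probes by averages of sheets. This changes the face weights by $o(\mu^3)$ and proves (6.1).

For a door $B=(\tau,f,\tau')$, put
$$\nu(B)=\nu(f)\,m(\tau)m(\tau')/m(f)^2.$$

From now on we work at one edge $e$ in each orbit, with length $\ell$ and flux $\Phi$. Let $P$ be the Markov chain on its faces that crosses a forward tile $\tau$ from $x$ with probability $m(\tau)/m(x)$. Its stationary law is $\bar m(x)=m(x)/m(e)$. By rotational symmetry of the flat limit, every arc of length at least $\varepsilon^3/10$ has $\bar m$-mass comparable to its length.

**Step 2: short paths.** We claim that there are an integer $b$ independent of $\varepsilon$, a constant $c>0$, and a number $\theta_0=\ell+O(\varepsilon^3)$, such that
$$P^{b+1}(x,x')\ge c\,\varepsilon^{-3}\,\bar m(x')\tag{6.2}$$
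whenever the angle from $x$ to $x'$ is within $\varepsilon^3$ of one of the numbers $g_j=b\theta_0+t_j\ell$.

By the counting principle, it suffices to bound the continuous transition density in the flat limit. Use first a tile with angle $t_j\ell+O(\varepsilon^3)$, and then $b$ tetrahedra. The new lengths and $Y$-coordinates have density bounded below on their admissible set.

The admissible $Y$-coordinates have volume bounded below. Indeed, cluster those of the first tile near a point at distance less than 1 from the three coordinates of $x$. Choose the last intermediate coordinate in the same way for $x'$. Put the others near the midpoint of the two coordinates of $e$. This gives a nonempty open set, and compactness makes the bound uniform.

For the middle $b-2$ tetrahedra, restrict the four variables $s$ adjacent to $e$ to a sufficiently small fixed interval about $3/2$. By (4.2), varying the opposite length gives each angle a conditional density at least $c\varepsilon^{-3}$ on a common interval $[\theta_0-c\varepsilon^3,\theta_0+c\varepsilon^3]$. Their sum has density at least $c_b\varepsilon^{-3}$ within $(b-2)c\varepsilon^3/2$ of $(b-2)\theta_0$.

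The other three angles sum to $t_j\ell+2\theta_0+O(\varepsilon^3)$, with constant independent of $b$. Taking $b$ large proves (6.2).

**Step 3: steering.** Put $\kappa=\varepsilon^{1/10}$. Let $x,x'$ be random faces whose joint law is at most $C\varepsilon^{-1}\bar m\otimes\bar m$, and whose angular separation $\gamma$ is $\kappa+O(\varepsilon)$. We construct a random path from $x$ to $x'$, sweeping the angle $\gamma$, such that
$$\Pr(\text{the path uses }\tau)\le C\kappa\,m(\tau)/\Phi.\tag{6.3}$$

The numbers $b+t_j$ form a basis of a real cubic field. For each $T\ge1$, the pigeonhole principle gives a nonzero integer combination of them with coefficients $O(T)$ and absolute value $O(T^{-2})$. Its field norm is bounded below, so its absolute value is $\asymp T^{-2}$. Using these combinations greedily at dyadic scales, we can approximate any bounded real number within $O(T^{-2})$, with coefficients $O(T)$.

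Round $\gamma$ to a multiple $\gamma'$ of $\varepsilon^3/4$. Subtract the largest possible integer multiple of $g_1+g_2+g_3$, leaving $O(\varepsilon)$. Apply the approximation to the remainder divided by $\ell$, with $T=\varepsilon^{-2/3}$. Since $g_j=(b+t_j)\ell+O(\varepsilon^3)$, we obtain integers $n_j\asymp\varepsilon^{-9/10}$ with
$$\gamma'=n_1g_1+n_2g_2+n_3g_3+O(\varepsilon^{7/3}).$$
Spread the error over the $N=\sum n_j$ terms. As $\frac73+\frac9{10}>3$, we get numbers $0=o_0<\dots<o_N=\gamma'$, depending only on $\gamma'$ and $e$, whose increments are each within $\varepsilon^3/4$ of some $g_j$.

Put $x_0=x$ and $x_N=x'$. Choose the other $x_i$ independently according to $\bar m$, conditioned to lie within $\varepsilon^3/4$ of $\operatorname{angle}(x)+o_i$. Join consecutive $x_i$ by $b+1$ steps of $P$, conditioned on their endpoints.

There are $O(\varepsilon^{-2})$ possible values of $\gamma'$. So $\operatorname{angle}(x)+o_i$ falls in a given arc of length $\varepsilon^3$ with probability $O(\varepsilon^{-2}\cdot\varepsilon^{-1}\cdot\varepsilon^6)=O(\varepsilon^3)$. Also, $x$ and $x'$ each have law at most $C\bar m$. It follows that every pair $(x_i,x_{i+1})$ has law at most $C\varepsilon^{-3}\bar m\otimes\bar m$.

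By (6.2), each block of $b+1$ steps therefore has law at most $C$ times that of the stationary chain. Summing over the $O(\kappa/\varepsilon)$ steps proves (6.3).

**Step 4: the stars.** Let $B$ be a door at angle $\beta$. Let $r_B$ be the restriction of $m/\Phi$ to the tiles whose initial angle lies in $[\beta-\kappa,\beta+\kappa)$. This is a unit flow. Its entrance and exit laws are at most $C\varepsilon^{-1}\bar m$, and they are supported within $O(\varepsilon)$ of $\beta-\kappa$ and $\beta+\kappa$.

Let $r'_B$ be the unit flow that steers from the entrance law to the start of $B$, crosses the two tiles of $B$, and steers to the exit law. Then $z_B=r'_B-r_B$ is a circulation supported within $2\kappa$ of $\beta$.

If $B$ is chosen with probability $\nu(B)/(2\Phi)$, its initial and final faces have laws at most $C\bar m$, by (6.1). So Step 3 applies to both steered paths. The flows $r_B$ and the door tiles satisfy the same bound directly from (6.1). Hence
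$$\sum_B\nu(B)|z_B|\le C\kappa\,m.\tag{6.4}$$

Arrange the doors in angular order as intervals of lengths $\nu(B)$ on a circle of length $2\Phi$, and pair antipodal points. This gives weights $\lambda_a$ on pairs $a=\{B,B'\}$, with total weight $\Phi$ and marginal $\nu$. Paired doors are separated by an angle bounded below.

Say that a door $E$ is *far from $a$* if it is more than $5\kappa$ from both doors of $a$. The pairs from which $E$ is far have total weight $\Phi_E\ge\Phi/2$. Define
$$c_a=\frac m\Phi+z_B+z_{B'}-\sum_{E\text{ far from }a}\frac{\nu(E)}{\Phi_E}\,z_E .$$
Then $\sum_a\lambda_ac_a=m$ exactly.

Within $2\kappa$ of $B$ or $B'$, the last sum vanishes. There $c_a$ is nonnegative, and its entire unit flux passes through the door. Elsewhere, (6.4) gives
$$c_a\ge(1-C\kappa)\,m/\Phi.\tag{6.5}$$

Decompose $c_a$ into simple directed cycles. Each passes through $B$ and $B'$ on every turn, so it turns exactly once. These cycles are stars marked at $a$, and their weights sum to one. Multiply their weights by $\lambda_a$.

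Condition (A1) is the identity $\sum\lambda_ac_a=m$. Condition (A2) holds because $\nu(B)$ does not depend on $e$. Finally, $\pi_{\tau,e}(a)=\lambda_ac_a(\tau)/m(\tau)$, and the pairs with a door within $3\kappa$ of $\tau$ have total weight $O(\kappa)\Phi$. So (6.5) gives (A3) with error $O(\kappa)$, which is less than $\delta$ for small $\varepsilon$. ∎

## 7. Proofs of the main theorems

### Proof of Theorem C

Fix $\omega$ and $\varepsilon$ as in Proposition 6.1. Let $m=(1+o(1))m_0$ be any invariant cycle whose degrees agree on the two sides of each $S_j$. Far enough along the sequence, Proposition 6.1 and Theorem 2.2 express $m$ as a positive combination of count vectors of assemblies.

Realize each assembly using the cells in $\mathbb H^3$ constructed in Section 5. The angle around each edge is $2\pi$. So the assembly is a compact hyperbolic manifold with holonomy in $\Gamma$, and its boundary develops onto sheets. Each boundary component covers one side of some $S_j$, and the covering degrees add up to the degrees of the count vector.

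Equality of the degrees on opposite sides is an integer linear condition on the coefficients of our combination. Taking disjoint unions, we may therefore assume that every assembly $M$ in the combination satisfies it.

The boundary of $M$ has a collar whose width is bounded below in terms of $\varepsilon$. On this collar the metric is $o(1)$-close in $C^2$ to $dt^2+\cosh^2t\,g_{S_j}$. Interpolating with that metric gives the double of $M$ a negatively curved metric in which $\partial M$ is totally geodesic. Hence each component of $M$ has a hyperbolic fundamental group, in which the boundary subgroups form a malnormal quasiconvex family.

By hyperbolization and Agol's theorem [Ag], the fundamental group of each component of the double is virtually compact special. This property passes to quasiconvex subgroups [Ha]. So Lemma 2.1 applies to $(M,\partial M)$.

In the resulting cover, the boundary components over $S_j$ are isomorphic covers, and equally many lie over each side. Glue them in pairs. The two pieces at each gluing develop onto opposite sides of the same sheet. We obtain a closed hyperbolic manifold $\widehat M$ with holonomy in $\Gamma$.

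A closed hyperbolic manifold is complete. So the holonomy group $\Pi$ of each component projects isomorphically onto a cocompact lattice of $\mathrm{PSL}_2(\mathbb C)$.

Each such $\Pi$ contains a conjugate of a finite-index subgroup of some $\phi_j(\Lambda_j)$. By Proposition 3.1(a), the map $F_j$ is $o(1)$-Lipschitz into $Y$ and uniformly quasi-isometric into $\mathbb H^3$. This gives the assertion about translation lengths.

In $\Gamma\backslash\widehat X$, the cones on paired boundary components cancel. So the fundamental class of $\widehat M$ maps to a positive multiple of the class of the count vector of $M$. It follows that $[m]$ lies in the span of the classes $[\Pi]$.

Now take $m$ from Proposition 5.1, and let $\zeta$ be a signed cycle with zero degrees representing a given class $\xi\in H_3(\Gamma)$. The argument applies to both $m$ and $m+t\zeta$, provided $t>0$ tends to zero sufficiently fast along the sequence. Subtracting shows that $\xi$ lies in the span. ∎

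### Proof of Theorem A

Let $\Gamma$ be a torsion-free finite-index subgroup of the norm-one group of an order in $A$. Since $A$ is a division algebra, $\Gamma$ is a cocompact lattice in $\mathrm{PSL}_2(\mathbb C)\times H$ [MR]. The first factor corresponds to the given embedding of $k$. The group $H$ has a factor $\mathrm{PSL}_2(\mathbb C)$ for each other complex place, and a factor $\mathrm{PSL}_2(\mathbb R)$ for each real place at which $A$ splits.

Let $r_2$ be the number of complex places. The volume forms of the $r_2$ factors $\mathbb H^3$ are linearly independent parallel forms on the closed manifold $\Gamma\backslash X$. They are harmonic, so integrating them defines a surjection
$$H_3(\Gamma;\mathbb R)\to\mathbb R^{r_2}.\tag{7.1}$$
In particular, $H_3(\Gamma;\mathbb R)\ne0$. Apply Theorem C with $\eta=1$, and let $\Pi$ be any of the resulting subgroups. Its traces are algebraic integers in $k$. Its invariant trace field $k'\subset k$ is not real, since $\Pi$ is a lattice [MR].

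Suppose $k'\ne k$. Then some embedding $\sigma:k\to\mathbb C$ other than the inclusion restricts to the identity on $k'$. Because $k'$ is not real, $\sigma$ is neither real nor the complex conjugate of the inclusion. So it defines a complex factor of $H$.

For every $\gamma\in\Pi$ we have $\sigma(\operatorname{tr}^2\gamma)=\operatorname{tr}^2\gamma$. Thus $\gamma$ has the same translation length in that factor as in the first, which contradicts Theorem C. Hence $k'=k$. The invariant quaternion algebra of $\Pi$ is then a four-dimensional $k$-subalgebra of $A$, so it equals $A$. This proves (1).

By Borel's theorem, the regulator identifies $\mathcal B(k)\otimes\mathbb R$ with $\mathbb R^{r_2}$. The Bloch invariant of $\Pi\backslash\mathbb H^3$ lies in $\mathcal B(k)\otimes\mathbb Q$, and its regulator is the vector of volumes of the Galois conjugate representations [NY; Ne, §2]. That vector is the image of $[\Pi]$ under (7.1). By Theorem C, these vectors span $\mathbb R^{r_2}$. So the Bloch invariants span $\mathcal B(k)\otimes\mathbb Q$, proving (2). ∎
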